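\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cardy}{Cardy}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Cardy's formula for 2D divide and colour models\\ in ergodic and scale-free environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Divide the plane into bounded cells, at most three of which meet at any point, and colour the cells by independent fair coins. Suppose that the division is ergodic, possibly only modulo scaling, and that the squared diameters of the cells, weighted by their degrees, have finite mean per unit area. We prove that Cardy's formula then holds for almost every division and every Jordan domain, after a deterministic linear change of coordinates. The change is trivial when the law has a rotational symmetry of order at least three. We assume no mixing, no positive association, no crossing estimates, and no uniform bound on the degrees, shapes or sizes of the cells. On the triangular lattice, this gives Cardy's formula for the divide and colour model built on any ergodic, rotation invariant bond process whose clusters have square integrable diameter. It also gives Cardy's formula for site percolation on the cells of mated-CRT maps in $\gamma$-Liouville quantum gravity, for $0<\gamma\le\sqrt2$. Our method starts from a recent orthogonality identity and shows that an associated Hermitian form is degenerate.
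\end{abstract}

\section{Introduction}

\subsection{Definition of the model and main results}

Critical percolation in the plane is expected to have a single scaling limit, whatever the lattice and whatever short range dependence the model has. The first test of this belief is Cardy's formula \cite{Cardy}, proved by Smirnov \cite{Smirnov} for independent site percolation on the triangular lattice. A natural dependent model on which to try it is H\"aggstr\"om's \emph{Divide and Colour (DaC) model} \cite{DaC}, in which one samples a bond configuration and gives each of its clusters a random colour. B\'alint, Camia and Meester \cite{BCM} showed that on the triangular lattice, with subcritical Bernoulli bonds, the critical colouring probability is $1/2$. They conjectured (\cite{BCM}, Conjecture 1.9) that at this point the scaling limit is that of Bernoulli percolation, for all subcritical random cluster measures.

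Behind the conjecture lies a more general principle: the way in which the plane is divided should not matter, provided that the pieces are not too large. In this paper we prove this principle for crossing probabilities, under a single moment condition.

A \emph{division} is a locally finite plane graph $\Gamma$ in which every vertex has degree three, every face is bounded, and every edge has different faces on its two sides. Edges are Jordan arcs, or Jordan curves without vertices. We call the faces \emph{cells} and the vertices \emph{junctions}. Each cell is coloured black or white with probability $1/2$, independently, and $\Pp_\Gamma$ denotes the law of the colours.

A \emph{quad} $Q=(D;a_1,a_2,a_3,a_4)$ is a bounded Jordan domain with four boundary points in cyclic order. It is \emph{crossed} if the union of the closed black cells contains a path in $\overline D$ between the arcs $a_1a_2$ and $a_3a_4$. Let $\varphi$ map $D$ conformally onto an equilateral triangle of side one, sending $a_1,a_3,a_4$ to the corners. In Carleson's form, Cardy's formula is $\Cardy(Q)=|\varphi(a_2)-\varphi(a_1)|$.

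Now let $\Gamma$ be random. For a cell $c$, let $z_c$ be the lexicographically smallest point of its closure, let $\deg(c)$ be the number of junctions on its boundary, and put
\[
e(c)=(1+\deg(c))\diam(c)^2 .
\]
A measurable function $f(\Gamma,c)\in[0,\infty]$ is \emph{covariant} if $f(s\Gamma+z,sc+z)=s^2f(\Gamma,c)$ for all $s>0$ and $z\in\C$. We call $\Gamma$ \emph{self-averaging} if there is a measure $\mathbb Q$ on pairs $(\Gamma,c)$ such that for each covariant $f$, almost surely,
\begin{equation}\label{av}
\lim_{\delta\to0}\ \sum_{c\in\delta\Gamma,\ z_c\in R}f(\delta\Gamma,c)=\langle f\rangle\,|R|,\qquad \langle f\rangle:=\int f\,d\mathbb Q,
\end{equation}
for all rectangles $R$ parallel to the axes. It has \emph{finite energy} if $\langle e\rangle<\infty$.

\begin{Theorem}[Universality]\label{main}
Let $\Gamma$ be a self-averaging division with finite energy. There is a deterministic invertible real-linear map $x:\C\to\C$ such that, for almost every $\Gamma$ and all quads $Q$,
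\[
\lim_{\delta\to0}\Pp_{\delta\Gamma}(Q\text{ is crossed})=\Cardy(x(Q)).
\]
If the law of $\Gamma$, modulo scaling, is invariant under a rotation of order at least three, then one can take $x$ to be the identity.
\end{Theorem}

The map $x$ is a null vector of an explicit Hermitian form, defined in \eqref{defM}. The averaging hypothesis is only a way of covering two notions of ergodicity at once.

\begin{Proposition}[Ergodic divisions]\label{erg}
A random division is self-averaging in each of the following cases.
\begin{enumerate}
\item[(a)] Its law is invariant and ergodic under a lattice of translations, or under all translations.
\item[(b)] Its closed cells form a cell configuration which is translation invariant modulo scaling and ergodic modulo scaling in the sense of \cite{GMS}, and the cell $c_0$ containing the origin satisfies $E[e(c_0)/|c_0|]<\infty$. In this case the energy is finite.
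\end{enumerate}
\end{Proposition}

In the DaC model on the triangular lattice, the cells are the unions of the hexagons of the bond clusters.

\begin{Corollary}[The DaC model]\label{dac}
Take a bond process on the triangular lattice which is ergodic under the lattice translations and invariant under rotation by $2\pi/3$. Assume that the cluster $C_0$ of the origin satisfies $E[\diam(C_0)^2]<\infty$. Then for almost every bond configuration, the crossing probabilities of the DaC model with colouring probability $1/2$ converge to Cardy's formula in all quads. This applies to the random cluster measures with $q\ge1$ and $p<p_c(q)$.
\end{Corollary}

Some condition on the size of the cells is needed. For critical Bernoulli bond percolation all clusters are finite, but with probability bounded away from zero one cluster crosses a given quad in both directions. The conditional crossing probability is then $1/2$.

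\subsection{Other models}

Theorem \ref{main} also applies to environments that have no typical length scale. Fix $\gamma\in(0,\sqrt2]$. Take a $0$-quantum cone and an independent whole-plane space-filling SLE$_{16/\gamma^2}$ curve $\eta$, parametrised by $\gamma$-Liouville quantum gravity (LQG) mass, with $\eta(0)=0$; see \cite{DMS,Tutte}. Let $\vartheta$ be uniform in $[0,1]$, independently. The sets $\eta([k+\vartheta-1,k+\vartheta])$, $k\in\mathbb Z$, are the cells of the \emph{mated-CRT map} in its LQG embedding, seen from a point that is typical for Lebesgue measure.

\begin{Corollary}[Liouville quantum gravity]\label{lqg}
For every $\gamma\in(0,\sqrt2]$, almost surely, the crossing probabilities of site percolation with parameter $1/2$ on these cells converge to Cardy's formula in all quads.
\end{Corollary}

Thus percolation recovers the conformal structure of the LQG surface from the graph. To our knowledge, this was known only for uniform triangulations, which correspond to $\gamma=\sqrt{8/3}$, by work of Holden and Sun \cite{HS}. The restriction $\gamma\le\sqrt2$ ensures that the cells have no pinch points.

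\subsection{Scaling limits}

The closest earlier result is the proof of the annealed Cardy formula for Poisson--Voronoi percolation in the preprint \cite{OAI}. We take two things from it. One is the orthogonality identity of Lemma \ref{orth}(a), which grew out of the loop representation of Khristoforov and Smirnov \cite{KS}. The other is the idea of passing from closed interfaces to open ones by completing the latter. Feng \cite{Feng} has described a heuristic adaptation to the high temperature Ising model, in which one conditions on the bond clusters. The obstruction caused by a non-equilateral embedding was identified by Beffara \cite{Beffara}. Our hypotheses are modelled on those under which Gwynne, Miller and Sheffield \cite{GMS} prove an invariance principle for random walk.

The proof in \cite{OAI} uses known crossing estimates and resamples the Poisson geometry. Neither is available here, so we work in one fixed realisation of the division. The derivation of crossing estimates from the energy, the construction of a Lipschitz potential, the second moment bound on exceptional interfaces and the degeneracy argument are what make this possible.

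Several predictions of \cite{BCM} remain open after this paper. We treat crossing probabilities, and do not carry out the passage to the full loop ensemble as in \cite{CN}. For $q<1$, the moment condition is not known to us up to $p_c(q)$. Most importantly, we use the symmetry between the two colours, so we say nothing about the DaC model on the square lattice.

\subsection{Strategy of the proof of Theorem \ref{main}}

One can attach a cube root of unity to each junction on an interface, and add these roots with weights, after erasing loops from the chain of cells on one side. Suppose that the weights are the discrete derivative of a real linear function. Then the real part of the sum is the increment of the function, while the imaginary part has no apparent geometric meaning.

The identity of \cite{OAI} says that the squares of these sums, added over all interfaces, give the squared norm of the weights. Part of this total is used up by microscopic loops. What remains per unit area is a deterministic Hermitian form $M$ on the real-linear maps $x:\C\to\C$. If $M(x)=0$, nothing is left for the interface that defines Smirnov's observable, and this is the Cauchy--Riemann equation in the coordinate $x$.

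The task is therefore to show that $M$ is degenerate. The sums along large closed loops are small, because they form the tail of a convergent series. We deduce that the sum along an open interface is the increment of a Lipschitz function $\psi^x$. A priori this function may depend on the environment and on the subsequence of scales. At a point of differentiability, colour switching shows that the derivative of $\psi^x$ vanishes for some $x\neq0$. Applying the identity in a small square around that point gives $M(x)=0$.

\subsection{Outline of the paper}

Section \ref{prelim} contains the notation, the identity and the crossing estimates. In Section \ref{degenerate} we prove that $M$ is degenerate. Theorem \ref{main} and the remaining results are proved in Section \ref{rest}.

\section{Preliminaries}\label{prelim}

\subsection{Basic definitions and notation}

We write $\tau=e^{2\pi i/3}$, $B(z,r)$ for a disc and $\Ann(z;r,R)$ for an annulus. The symbols $\Pp$ and $\E$ refer to the colours only.

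The edges between cells of different colours form the \emph{interface}. Its finite components are simple closed curves, called \emph{loops}. An oriented simple path $\alpha$ in $\Gamma$ between two junctions is \emph{present} if the cells on its left are black and those on its right are white. We denote the probability of this event by $w(\alpha)$. For a set $\cL$ of paths, $w(\cL)=\sum_{\alpha\in\cL}w(\alpha)$ is the expected number that are present.

A set of cells with connected union can be \emph{merged} into one cell, by deleting the edges between its members. A \emph{domain} is a finite set $U$ of cells whose complement has connected union. Merging the complement into one \emph{outer cell} gives a finite division of the sphere, the \emph{wired division} of $U$. A bounded open set with connected complement is identified with the domain of the cells whose closures it contains. An \emph{arc} of $U$ is a path that borders only cells of $U$ and whose two ends touch the outer cell. Sums over arcs inside an expectation are over the arcs that are present.

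Let $L$ be a loop. At each junction of $L$, one edge is not on $L$; we call it the \emph{spare edge}. Two junctions are equivalent if their spare edges lie in the same component of $\Gamma\setminus L$. The equivalence classes are the \emph{rims} of $L$. Let $t,t'$ be consecutive members of a rim. Following the boundary of their component shows that the cell bordering $L$ just after $t$, on that side, also borders it just before $t'$. Conversely, a cell that borders $L$ twice separates the spare edges in between from the others on its side. Hence:
\begin{enumerate}
\item[(R1)] Two junctions with spare edges on the same side are equivalent if and only if no cell on that side borders both parts of $L$ between them.
\item[(R2)] The spare edges of a rim are crossed by a simple cycle of cells of one colour. We say that the rim \emph{passes through} these cells.
\end{enumerate}
A \emph{step} of a path is an interior junction whose spare edge points to the left. It is \emph{essential} if no cell borders the path on the left both before and after it. From (R1) we get:
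\begin{enumerate}
\item[(R3)] Let $\alpha$ be a part of a loop. Suppose that a cell $O$ lies on the left just before and just after $\alpha$, but not along $\alpha$. Then the essential steps of $\alpha$ and its two ends form a rim.
\end{enumerate}

Number the cells at a junction $t$ counterclockwise as $c_0,c_1,c_2$, and let $e_j$ be the edge between $c_{j+1}$ and $c_{j+2}$, with indices modulo 3. If the spare edge at $t$ is $e_j$, put $j(t)=j$. For complex weights $g$ on the junctions and a rim $\rho$, define
\[
Z(\rho;g)=\sum_{t\in\rho}g(t)\,\tau^{j(t)} .
\]
For a path $\alpha$, define $Z(\alpha;g)$ by the same sum over its essential steps.

For a function $y$ on $\C$, write $y(c)=y(z_c)$ and $\partial y(t)=\frac{2i}{\sqrt3}\sum_k\tau^{-k}y(c_k)$. Then
\begin{equation}\label{deriv}
\tau^j\partial y(t)=y(c_{j+1})-y(c_{j+2})+\frac{2i}{\sqrt3}\Big(y(c_j)-\frac{y(c_{j+1})+y(c_{j+2})}2\Big).
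\end{equation}
If $y$ is real, the real part is the increment of $y$ across the spare edge. So $\re Z(\rho;\partial y)=0$ for a rim, and $\re Z(\alpha;\partial y)$ is the increment of $y$ from the first to the last cell on the left of $\alpha$. If $d(t)$ is the largest diameter of a cell at $t$, then $|\partial y(t)|$ is at most a constant times $d(t)$ times the Lipschitz constant of $y$ near $t$. After merging cells we keep the original weights at the junctions that survive.

\subsection{Preliminary results}

Part (a) of the first lemma is from \cite{OAI}, and part (b) is Smirnov's colour switching in the form of \cite{KS}. We include the proof because our cells need not be simply connected.

\begin{Lemma}\label{orth}
Consider a finite division of the sphere and any weights $g$.
\begin{enumerate}
\item[(a)] Summing over the rims of all loops, $\E\sum_\rho|Z(\rho;g)|^2=\frac34\sum_t|g(t)|^2$.
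\item[(b)] Let $o$ be a junction with $g(o)=0$. Condition on its cell $c_j$ being white and its other two cells being black, and let $\rho_j$ be the rim containing $o$. Then $\tau^j\,\E Z(\rho_j;g)$ does not depend on $j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The interface is uniform on the set $\mathcal I$ of even subgraphs. Fix junctions $t\ne t'$. A \emph{theta configuration} is a subgraph made of three disjoint paths from $t$ to $t'$ and of closed curves disjoint from them. By planarity, there is an $\ell$ such that the three paths join $e_j(t)$ to $e_{\ell-j}(t')$, for $j=0,1,2$.

Let $L$ be a closed curve through $t$ and $t'$ whose spare edges $e_j(t)$ and $e_k(t')$ are in the same component of $\Gamma\setminus L$. Fix a path from $t$ to $t'$ in that component. Taking the symmetric difference with it is a bijection from the even subgraphs containing $L$ to the theta configurations containing $L$. Summing over $L$, the probability that $t,t'$ are in the same rim with $j(t)=j$ and $j(t')=k$ equals $n_{j+k}/|\mathcal I|$, where $n_\ell$ is the number of theta configurations of type $\ell$.

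The coefficient of $g(t)\overline{g(t')}$ in (a) is therefore $|\mathcal I|^{-1}\sum_\ell n_\ell\sum_j\tau^{2j-\ell}=0$. The diagonal coefficient is the probability $3/4$ that $t$ is on the interface. For (b), take $t=o$. The coefficient of $g(t')$ in $\E Z(\rho_j;g)$ is $4|\mathcal I|^{-1}\sum_\ell n_\ell\tau^{\ell-j}$.
\end{proof}

Conditioning on the colours of $k$ cells multiplies the bound in (a) by at most $2^k$. Apply this to a wired division with a black outer cell, with zero weights at the junctions touching that cell. By (R3), every domain satisfies
\begin{equation}\label{bessel}
\E\sum_{\alpha\text{ arc}}|Z(\alpha;g)|^2\le2\sum_t|g(t)|^2 .
\end{equation}

Let $\cX$ be the two-dimensional complex vector space of real-linear maps $x:\C\to\C$. For $x\in\cX$ we define some covariant functions. To get $f^x$, share $\frac34|\partial x(t)|^2$ equally among the three cells at each junction $t$. To get $f^x_k$, share $\sum_{\rho\text{ rim of }L}|Z(\rho;\partial x)|^2$ equally among the cells bordering $L$, for each loop $L$ with at most $k$ edges, and take the expectation over the colours. We allow $k=\infty$. Put $m(x)=\langle f^x\rangle$, which is finite, $m_k(x)=\langle f_k^x\rangle$, and
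\begin{equation}\label{defM}
M(x)=m(x)-m_\infty(x).
\end{equation}

From now until Section \ref{ends}, we fix a realisation of $\Gamma$ for which \eqref{av} holds for $e$ and for all these functions. By polarisation, this involves only countably many conditions. We work in $\delta\Gamma$, and $o(1)$ refers to $\delta\to0$. The \emph{mesh} is the largest diameter of a cell meeting the bounded region under consideration.

\begin{Lemma}\label{averages}
The mesh tends to zero, $m_k(x)\uparrow m_\infty(x)\le m(x)$, and the following hold.
\begin{enumerate}
\item[(a)] For compact $Y$, $\limsup\sum_{t\in Y}d(t)^2\le\langle e\rangle|Y|$.
\item[(b)] For real $\eta\in C_c^\infty(\C)$ we have $\frac34\sum_t|\eta\,\partial x|^2\to m(x)\int\eta^2$. The sum of $|Z(\rho;\eta\,\partial x)|^2$ over the rims of loops with at most $k<\infty$ edges has expectation tending to $m_k(x)\int\eta^2$.
\item[(c)] For bounded $Y$, the sum of $|Z(\rho;\partial x)|^2$ over the rims of loops in $Y$ with more than $k$ edges has expectation at most $C_Y(m_\infty(x)-m_k(x))+o(1)$. In particular, for loops in $Y$ of diameter at least a fixed $\epsilon>0$, the expectation tends to zero.
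\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that for arbitrarily small $\delta$, a cell of diameter $d\ge\epsilon$ meets $B(0,1)$. Rescale by $1/(1+d)$. The measure $\sum_ce(c)\delta_{z_c}$ then has an atom of mass at least $\epsilon^2/(1+\epsilon)^2$ in the closed unit disc. This contradicts its convergence to a multiple of Lebesgue measure. So the mesh tends to zero.

Loops with at most $k$ edges now have vanishing diameter. Freezing $\eta$ on each of them gives an error whose total square is at most $Ck\,(\text{mesh})^2\sum d(t)^2$. So (a), (b) and (c) follow from \eqref{av}. Comparing (b) with Lemma \ref{orth}(a) in a large wired disc gives $m_k\le m$. Monotone convergence gives the rest.
\end{proof}

All estimates below hold for sufficiently small $\delta$. How small may depend on the sizes of the shapes involved, and is locally uniform in their positions. Errors of the order of the mesh are ignored in geometric descriptions. The constants $c,C,\beta>0$ may depend on $\langle e\rangle$ and $x$. By a black circuit we mean a closed curve inside the black set.

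\begin{Lemma}\label{rsw}
\begin{enumerate}
\item[(a)] The largest number of edge-disjoint interface paths crossing $\Ann(z;r,2r)$ has all its moments bounded, by constants independent of $z$ and $r$.
\item[(b)] Let $\ell$ be a polygonal curve or a circle, and $\epsilon>0$. There is a black circuit which surrounds $\ell$ and stays within distance $\epsilon$ of it, with probability at least a constant depending only on $\epsilon/\mathrm{length}(\ell)$.
\item[(c)] The probability of a monochromatic crossing of $\Ann(z;r,R)$ is at most $C(r/R)^\beta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Each crossing contains an arc joining the long sides of one of four rectangles of size $r/5\times4r$. Let $N$ be the number of such arcs in one rectangle, and let $y$ be the coordinate along its short side. Each arc has $|\re Z(\alpha;\partial y)|\ge r/6$, so $\E N\le C$ by \eqref{bessel}.

Order the arcs along the rectangle. The $j$-th is determined by the cells that border or precede it. The arcs after the $(j+1)$-th border none of these cells. Hence $\Pp(N\ge j+k+1)\le\Pp(N\ge j)\Pp(N\ge k)$, and $N$ has an exponential tail.

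(b) Let $R=2^nr$. Let $y$ equal $1$ on $B(z,2r)$ and $0$ outside $B(z,R/2)$, and be linear in $\log|\cdot-z|$ in between. Then $\sum_t|\partial y|^2\le C/n$. In a large wired disc we have $Z(\rho;\partial y)=iW(\rho)$ with $W$ real.

Choose a path of $\Gamma$ from an edge $f$ in $B(z,r/2)$ to an edge $f'$ outside $B(z,2R)$. One exists on the boundary of the union of the cells meeting a segment. If the path enters a junction $t$ by $e_j$ and leaves by $e_k$, put $g(t)=\frac23(\tau^{-k}-\tau^{-j})$. Put $g=0$ elsewhere. If $C_\rho$ is the component of $\Gamma\setminus L$ that defines $\rho$, then
\[
H(\rho):=\one\{f'\subset C_\rho\}-\one\{f\subset C_\rho\}=\re Z(\rho;g).
\]
By polarisation of Lemma \ref{orth}(a),
\[
\E\sum_\rho H(\rho)W(\rho)=\frac12\sum_t\big(\im(\tau^k\partial y(t))-\im(\tau^j\partial y(t))\big)=\sqrt3 .
\]
Indeed, by \eqref{deriv} each term is $-\sqrt3$ times the change from $e_j$ to $e_k$ in the mean of $y$ over the two sides of the edge, so the sum telescopes. By Cauchy--Schwarz, the expected number of rims with $HW\ne0$ is at least $cn$.

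A loop has at most two rims with $H\neq0$. By (a), the loops crossing $\Ann(z;r,2r)$ or $\Ann(z;R/2,R)$ contribute $O(1)$. Any other contributing loop lies in $\Ann(z;r,R)$. It separates $f$ from $f'$, either alone or together with one cell that it borders twice. In both cases the cells along it contain a monochromatic circuit around $z$. Its diameter is then comparable to its largest distance from $z$, so it crosses one of $Cn$ fixed annuli as in (a). The number $N'$ of these loops thus has $\E N'\ge cn-C$ and $\E N'^2\le Cn^2$. For a fixed large $n$ we get $\Pp(N'>0)\ge c$.

By colour symmetry, annuli of a fixed ratio contain black circuits with probability at least $c$. This gives (c), by independence. For (b), use the FKG inequality to place small circuits along $\ell$, so that their interiors cover it. The outer boundary of the union of the interiors is a black circuit.
\end{proof}

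The next lemma is the usual way of steering an interface.

\begin{Lemma}\label{block}
Let $U$ be a set of cells, and condition on the presence of some paths. Suppose that they lie, consistently oriented, on a Jordan curve which passes through no cell of $U$ meeting a given round or polygonal annulus. Then, with conditional probability at least $c$, no further interface path bordering only cells of $U$ crosses the annulus. The constant depends only on the shape of the annulus. For $\Ann(z;r,R)$, the probability is at least $1-C(r/R)^\beta$.
\end{Lemma}

\begin{proof}
Each cell of $U$ meeting the annulus lies on one side of the curve. Those on the left are black or unconditioned. By Lemma \ref{rsw}, with probability at least $c$ there is a circuit in the annulus such that all cells of $U$ on the left which meet it are black. Independently, there is such a white circuit for the right side. A further interface path stays on one side of the curve, so it cannot cross the corresponding circuit. For the last claim use disjoint annuli.
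\end{proof}

The colours of cells outside $U$ play no part in this proof. They may be conditioned on, and these cells may be merged.

\section{Degeneracy of the form $M$}\label{degenerate}

\begin{Theorem}\label{null}
There is a non-zero $x\in\cX$ with $M(x)=0$.
\end{Theorem}

The proof takes up this section and has four parts. Fix a sequence $\delta\to0$ and a non-principal ultrafilter on it. Within this section, limits in $\delta$ are taken along the ultrafilter. In Parts 1--3 we fix $x\in\cX$ and write $A(\alpha)=Z(\alpha;\partial x)$.

\medskip\noindent{\bf Part 1.}
We show that the values of $A$ on a cyclic chain of arcs nearly cancel. Let $K\ge100$ and $r>0$. A path from near $z$ to near $z'$ is \emph{tame} if, for $j=0,1,2,3$, it stays in $B(z',K^{j+1}r)$ after its first visit to $B(z',10K^jr)$, and the reversed path has the same property at $z$. Let $\tilde A(\alpha)$ be the part of $A(\alpha)$ that comes from steps outside $B(z,K^2r)\cup B(z',K^2r)$. Put $B^*(z)=B(z,2K^4r)$.

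\begin{Lemma}\label{cycle}
Let $3\le k\le8$, and take points $z_1,\dots,z_k$, indexed cyclically, for which the discs $B^*(z_i)$ are disjoint. Let $\Omega_1,\dots,\Omega_k$ be bounded open sets with connected complements and disjoint closures, such that $\Omega_i$ meets only the discs $B^*(z_i)$ and $B^*(z_{i+1})$.

Let $\cL_i$ be a set of tame arcs of $\Omega_i$ from near $z_i$ to near $z_{i+1}$. Assume that the end of any arc in $\cL_{i-1}$ can be joined to the start of any arc in $\cL_i$ by a curve in $B(z_i,2r)$ that avoids these arcs. Let $\hat\cL_i$ be a set of paths in $\Omega_i$ that border no cell contained in the discs $B^*$, such that each arc in $\cL_i$ contains one of them. Then
\begin{align}
\sum_{\alpha_i\in\cL_i}\ \prod_iw(\alpha_i)\,\Big|\sum_i\tilde A(\alpha_i)\Big|^2&\le C_Kr^2\prod_iw(\hat\cL_i)+o(1),\label{cyc1}\\
\sum_{\alpha\in\cL_i}w(\alpha)\,|A(\alpha)-\tilde A(\alpha)|^2&\le C_Kr^2\,w(\hat\cL_i).\label{cyc2}
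\end{align}
\end{Lemma}

\begin{proof}
Condition on the presence of $\alpha_1,\dots,\alpha_k$, which has probability $\prod w(\alpha_i)$. By Lemma \ref{block}, with conditional probability at least $c$, no further interface path crosses any of the annuli $\Ann(z_i;3r,6r)$. On this event, the interface leaving the end of $\alpha_{i-1}$ stays in $B(z_i,6r)$ until it reaches the start of $\alpha_i$. So the arcs lie on one loop $L$, and $L$ determines them.

Let $I_i^j$ be the part of $L$ from the first visit of $\alpha_{i-1}$ to $B(z_i,10K^jr)$ until the last visit of $\alpha_i$ to this disc. By tameness it lies in $B(z_i,K^{j+1}r)$. Hence, for $j\le2$, a cell bordering $I_i^j$ borders $L$ only within $I_i^{j+1}$. Also, no cell borders two of the arcs.

Put $B_i=B(z_i,K^2r)$. Every cell along $L$ either borders $L$ only along a single arc, or does so only within some $I^1_i\subset B_i$. By (R1), the essential steps of the arcs outside the discs $B_i$ belong to one rim $\rho$, and $\rho$ has no other junctions outside these discs.

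The junctions of $L$ in $B_i$ lie on $I_i^2$. Cut $L$ at a junction of $\rho$ on a third arc, outside the discs. A cell bordering $L$ on both sides of a junction in $B_i$ must border $I_i^2$, so it borders $L$ only within $I^3_i$. The junctions of $\rho$ in $B_i$ are therefore the essential steps in $B_i$ of the arc of $B^*(z_i)$ that contains $I_i^3$. It follows that
\[
\Big|\sum_i\tilde A(\alpha_i)\Big|^2\le C|Z(\rho;\partial x)|^2+C\sum_iY_i,\qquad
Y_i=\sum_{\alpha\text{ arc of }B^*(z_i)}|Z(\alpha;\one_{B_i}\partial x)|^2 .
\]
Sum over the tuples that are present and take expectations. The first term contributes $o(1)$, by Lemma \ref{averages}(c). The number of such tuples is at most the product of the numbers of present paths in the sets $\hat\cL_i$. These numbers are independent of each other and of the $Y_i$. Since $\E Y_i\le C_Kr^2$ by \eqref{bessel}, we obtain \eqref{cyc1}.

In the same way, the essential steps of $\alpha_i$ in $B_{i+1}$ are those of its last part, which is an arc of $B^*(z_{i+1})\cap\Omega_i$. The same holds at its start. So \eqref{bessel} and independence give \eqref{cyc2}.
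\end{proof}

\medskip\noindent{\bf Part 2.}
We construct the potential, using arcs that follow straight segments. Let $z\ne z'$ and $0<\theta\le1/100$, and let $r$ be small compared with $|z-z'|$. Take the rhombus with diagonal $[z,z']$ and angle $2\theta$ at $z$ and $z'$, and remove the closed discs of radius $r$ around these two points.

Let $\cS=\cS(z,z';\theta,r)$ consist of the arcs of this set that start at a cell meeting the first disc, end at a cell meeting the second, and are regular at both ends. \emph{Regular} at $z'$ means the following: for each $\varrho=2^jr\le|z-z'|/10$ with $j\ge1$, the arc first enters $B(z',\varrho)$ within distance $\theta\varrho/10$ of the diagonal, and afterwards stays in $B(z',2\varrho)$. Regularity at $z$ is the same condition for the reversed arc. These arcs are tame when $K^4r$ is small compared with $|z-z'|$.

For $\varrho$ as above, let $\cS^\varrho$ consist of the paths in the rhombus that run between the two discs of radius $\varrho$ and satisfy the regularity conditions for all radii at least $\varrho$. Every arc in $\cS$ contains such a path. We claim that
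\begin{equation}\label{thick}
w(\cS)\ge c(\theta,\varrho/r)\,w(\cS^\varrho),\qquad \liminf w(\cS)>0 .
\end{equation}
Given a path in $\cS^\varrho$, continue it from its end by a polygonal curve which joins the diagonal before radius $3\varrho/4$ and then follows it. Do the same at its start, and close the curve outside the rhombus. Surround the part of each continuation outside radius $\varrho/4$ by a thin polygonal annulus. Apply Lemma \ref{block} to the cells of the rhombus outside radius $\varrho/3$. With probability at least $c(\theta)$, the path extends to one in $\cS^{\varrho/2}$. Distinct paths have distinct extensions, so $w(\cS^{\varrho/2})\ge c(\theta)w(\cS^\varrho)$. The last step, down to radius $r$, is the same.

For the largest $\varrho$, a black and a white crossing of two thin rectangles along the diagonal produce a path in $\cS^\varrho$ between them. This proves \eqref{thick}.

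Let $v_{\theta,r}(z,z')$ be the limit of the $w$-average of $A$ over $\cS$. It is finite, by \eqref{bessel} and \eqref{thick}, and it is linear in $x$.

\begin{Lemma}\label{potential}
There is a Lipschitz function $\psi=\psi^x:\C\to\C$, depending linearly on $x$, such that for $r\le c|z-z'|$,
\[
|v_{\theta,r}(z,z')-\psi(z')+\psi(z)|\le C(\theta)\,r .
\]
\end{Lemma}

\begin{proof}
Take $K=100$. Apply Lemma \ref{cycle} to the families $\cS$ along the sides of a simple polygon, with $\theta$ so small that the rhombi are disjoint. For $\hat\cL_i$ use $\cS^\varrho$, with $\varrho$ comparable to $K^4r$. Divide by $\prod w(\cS)$, and use \eqref{thick} and Jensen's inequality. This gives, for small $r$,
\begin{equation}\label{poly}
\Big|\sum_iv_{\theta,r}(z_i,z_{i+1})\Big|\le C(\theta)\,r .
\end{equation}

Now complete $[z,z']$ to an equilateral triangle, and keep the families on the other two sides fixed. The hypotheses of Lemma \ref{cycle} still hold if the family on $[z,z']$ is replaced by $\cS(\tilde z,\tilde z';\tilde\theta,\tilde r)$, where $|\tilde z-z|,|\tilde z'-z'|\le r/100$ and $r/2\le\tilde r\le r$. Subtracting the two versions of \eqref{poly}, we get for $r\le c|z-z'|$ that
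\[
|v_{\theta,r}(z,z')-v_{\tilde\theta,\tilde r}(\tilde z,\tilde z')|\le C(\theta,\tilde\theta)\,r .
\]
Hence $v=\lim_{r\to0}v_{\theta,r}$ exists, does not depend on $\theta$, and satisfies $|v_{\theta,r}-v|\le C(\theta)r$. Choosing $r$ proportional to the displacement of the points shows that $v$ is locally Lipschitz off the diagonal, with a uniform constant.

By \eqref{poly}, $v$ sums to zero around triangles and simple quadrilaterals. Comparing a quadrilateral with the two triangles cut out by a diagonal gives $v(z,z')=-v(z',z)$. So $\psi(z)=v(0,z)$ has the required properties.
\end{proof}

\medskip\noindent{\bf Part 3.}
We extend the potential to all arcs of a rectangle, in mean square. For a path $\alpha$, let $\Delta\psi(\alpha)$ be the increment of $\psi$ from the first to the last cell on its left, and put $J(\alpha)=A(\alpha)-\Delta\psi(\alpha)$. By \eqref{deriv}, $J$ is a sum over the essential steps. We write $J(\alpha;Y)$ for the part that comes from steps in $Y$. It is a combination of real and imaginary parts of sums $Z$ with weights of size $O(d(t))$. So all bounds derived from Lemma \ref{orth}(a) apply to it.

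\begin{Proposition}\label{arcs}
Let $R$ be a rectangle and $\epsilon_0>0$. For all sufficiently small $r$,
\[
\lim_{\delta\to0}\ \sup_U\ \E\sum_{\alpha\text{ arc of }U}|J(\alpha)|^2\le\epsilon_0 ,
\]
where $U$ ranges over the domains that contain all cells inside $R$ and lie within distance $r/10$ of $R$. In particular, the limit is zero for the arcs of $R$ itself.
\end{Proposition}

\begin{proof}
We choose parameters in the following order: $s$ small, $\epsilon$ small, $K$ large, $r$ small. Let $R_s$ be the set of points of $R$ at distance at least $s$ from $\partial R$.

A path has a \emph{near miss} if, for some $b\in\partial R$ and some $\varrho=K^jr$ with $0\le j\le3$, it comes from outside $B(b,K\varrho)$, visits $B(b,10\varrho)$, and leaves $B(b,K\varrho)$ again. An arc that reaches $R_s$ is \emph{bad} if it has a near miss, or if one of its ends is within $\epsilon$ of the other end or of a corner. Otherwise it is \emph{good}.

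\smallskip\noindent\emph{Good arcs.}
Take an $r/10$-net of $\partial R$. Let $\alpha$ be good, and let $a,b$ be the net points nearest to its ends. Then $\alpha$ is tame. Cut off its two ends at the discs $B(a,r)$ and $B(b,r)$, and call the rest $\alpha'$. The discarded parts lie within distance $Kr$ of $a$ and $b$, so $\tilde A(\alpha)=\tilde A(\alpha')$ by tameness.

The path $\alpha'$ belongs to the set $\cL_{ab}$ of tame arcs which run between the two discs, in the $r/5$-neighbourhood of $R$ with these closed discs removed. This set does not depend on $U$. Let $\hat\cL_{ab}$ consist of the paths in the same region that run between $B^*(a)$ and $B^*(b)$ without bordering a cell contained in them. By Lemma \ref{rsw}(a),(c) and Cauchy--Schwarz, $\limsup_{\delta\to0}w(\hat\cL_{ab})$ tends to zero as $r\to0$, uniformly in $a$ and $b$.

Join $b$ to $a$ outside $R$ by at most seven segments, leaving and reaching $\partial R$ at right angles. Put families $\cS$ on them, with $\theta=\theta(\epsilon)$. Apply Lemma \ref{cycle} and average over these families. By \eqref{thick} and Lemma \ref{potential},
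\[
\sum_{\alpha'\in\cL_{ab}}w(\alpha')\,|\tilde A(\alpha')-\psi(b)+\psi(a)|^2\le C_{\epsilon,K}\,r^2\,w(\hat\cL_{ab})+o(1).
\]
There are $O(r^{-2})$ pairs $(a,b)$, so the limit of the sum of these bounds tends to zero with $r$.

Next, apply \eqref{bessel} to the disc of radius $K^2r$ around each net point. This shows that the expected sum of $|A-\tilde A|^2$ over the good arcs is $O_K(r)$. Finally, $\Delta\psi(\alpha)=\psi(b)-\psi(a)+O(r)$, and the expected number of good arcs is bounded. So the contribution of the good arcs tends to zero with $r$.

\smallskip\noindent\emph{The probability of bad geometry.}
Consider the interface paths in $U$ that run between the outer cell and $R_s$. Let $\mathcal B$ be the event that one of them ends within $\epsilon$ of a corner, or two disjoint ones end within $\epsilon$ of each other on the outer cell, or some arc reaching $R_s$ has a near miss. We claim that
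\begin{equation}\label{badprob}
\Pp(\mathcal B)\le C_s\epsilon^\beta+C_\epsilon K^{-\beta}.
\end{equation}
The corners are handled by Lemma \ref{rsw}(c). For the second case, follow one of the two paths from the outer cell until it has moved a distance $s/4$. The expected number of such pieces is at most $C_s$. Given one of them, Lemma \ref{block} bounds by $C_s\epsilon^\beta$ the probability that a disjoint path comes within $\epsilon$ of its end. To apply the lemma, close the piece outside the disc of radius $s/4$ and through the outer cell.

It remains to consider an arc with a near miss whose ends are $\epsilon$ apart. Fix $\varrho=K^jr$ and a $\varrho$-net of $\partial R$. For a net point $b$, let $n(b)$ be the expected number of interface paths in $U$, of either orientation, that start on the outer cell at distance at least $\epsilon/3$ from $b$ and stop on first entering $B(b,11\varrho)$. Such a path can be closed through this disc and the outer cell. By Lemma \ref{block}, it then leaves $B(b,K'\varrho)$ before ending with conditional probability at most $CK'^{-\beta}$.

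Taking $K'$ to be a large constant shows that $\sum_bn(b)$ is at most $C$ times the expected number of arcs of diameter at least $\epsilon/4$. Thus $\sum_bn(b)\le C_\epsilon$. Taking $K'=K/2$ now proves \eqref{badprob}.

\smallskip\noindent\emph{The second moment on bad arcs.}
By \eqref{bessel}, the steps outside $R_s$ contribute at most $Cs$ over all arcs. It remains to bound $J(\alpha;R_s)$ for bad arcs. A \emph{visit} of $\alpha$ is a maximal part that begins and ends in $R_s$ and stays in $R_{s/2}$. If $\alpha$ has $k$ visits, then $|J(\alpha;R_s)|^2$ is at most $k$ times the sum of the squared contributions of the visits.

Fix a visit, let $\alpha^-$ and $\alpha^+$ be the parts before and after it, and condition only on the presence of these two paths. Merge the outer cell and all cells on the left of $\alpha^\pm$ into one black cell. Merge the cells on their right into one or two white cells. The other cells are unconditioned.

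If $\alpha^-$ and $\alpha^+$ share a cell on the left, the visit contains no essential step of $\alpha$. Otherwise, the essential steps of $\alpha$ in the visit lie between its last contact with a left cell of $\alpha^-$ and its first contact with a left cell of $\alpha^+$. By (R3) they form a rim of the merged division, unless there is only one of them. By Lemma \ref{orth}(a), the conditional expectation of the squared contribution of the visit is at most a constant $C_R$. The bound is uniform in $\alpha^\pm$.

Let $N$ be the largest number of disjoint interface crossings between $R_s$ and the complement of $R_{s/2}$. In any configuration, at most $N^2$ possible pairs $(\alpha^-,\alpha^+)$ are present, and each has $k\le2N+1$. Moreover, all the reasons for being bad concern the part of $\alpha$ outside its visits. So if the pair comes from a bad arc, its presence implies $\mathcal B$. Therefore
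\[
\E\sum_{\alpha\text{ bad}}|J(\alpha;R_s)|^2\le C_R\,\E\big[(N+1)^3\one_{\mathcal B}\big]\le C_{R,s}\,\Pp(\mathcal B)^{1/2},
\]
by Lemma \ref{rsw}(a). With \eqref{badprob}, this completes the proof.
\end{proof}

\medskip\noindent{\bf Part 4.}
By Rademacher's theorem and linearity in $x$, there is a point $z_0$ at which all the functions $\psi^x$ are differentiable. The derivative $D\psi^x(z_0)$ is an element of $\cX$ that depends complex-linearly on $x$. Theorem \ref{null} follows from the next two lemmas. In both proofs $V$ is a square centred at $z_0$, with small side $\lambda$.

\begin{Lemma}\label{dependent}
There is a non-zero $x\in\cX$ with $D\psi^x(z_0)=0$.
\end{Lemma}

\begin{proof}
Otherwise $x\mapsto D\psi^x(z_0)$ is onto, and we can choose $x$ such that $D\psi^x(z_0)$ is the map $z\mapsto\re z$.

Let $S_0$ be the left side of $V$, $S_1$ its bottom, and $S_2$ the union of the other two sides. Attach rectangles of width $r\ll\lambda$ outside $V$ along $S_0$ and $S_1$, stopping at distance $r$ from the corners. Condition on both being crossed lengthwise by white paths. For fixed $r$, this has probability bounded away from zero. Let $U$ be the domain obtained by extending $V$ up to the two outermost such crossings. Given $U$, its cells are unconditioned.

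Split the outer cell of $U$ into three cells $O_0,O_1,O_2$ along $S_0,S_1,S_2$, meeting at a new junction $o$. Give weight zero to the new junctions. With $O_j$ white and the other two black, let $\gamma_j$ be the part of the loop through $o$ between its last contact with one black outer cell and its first contact with the other. By (R1), the rim $\rho_j$ consists of $o$, the ends of $\gamma_j$ and the essential steps of $\gamma_j$. So Lemma \ref{orth}(b) gives
\begin{equation}\label{rot}
\E A(\gamma_0)=\tau^{\pm1}\,\E A(\gamma_1)+o(1).
\end{equation}

We claim that for $j=0,1$, the limit of $\E|J(\gamma_j)|$ tends to zero as $r\to0$. By Lemma \ref{orth}(a), $J(\gamma_j)$ is bounded in $L^2$, so it suffices to show that it is small in probability. The two cases are symmetric, and we take $j=0$.

Let $\gamma_0^-$ be defined like $\gamma_0$, but without the extension along $S_1$. Follow the interface from the upper left corner. The two explorations agree until they reach $S_1$. By Lemma \ref{rsw}(c), the paths $\gamma_0$ and $\gamma_0^-$ are unlikely to come close to the three marked corners.

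Away from the corners, the cells of $O_0$ that $\gamma_0^-$ can touch really are white. So $\gamma_0^-$ is then a present arc of the deterministic rectangle obtained from $V$ by moving $S_0$ outwards by $2r$. The conditioning has probability bounded away from zero, so Proposition \ref{arcs} shows that on this event $J(\gamma_0^-)\to0$ in probability.

Now fix $s>0$. By Lemma \ref{block}, if $s'$ is small, then with high probability the interface stays within $s$ of $S_1$ from the time it first comes within $s'$ of $S_1$ until it touches $O_1$. If $r\ll s'$, then with high probability it also moves less than $s'/2$ between reaching $S_1$ and touching $O_1$. On these events, $\gamma_0$ and $\gamma_0^-$ have the same essential steps at distance more than $s$ from $S_1$. For each path, the other steps contribute $O(\sqrt s)$ in $L^2$, by Lemma \ref{orth}(a). This proves the claim.

Let $h_j$ be the limiting expected horizontal displacement of $\gamma_j$. For small $\lambda$, and then small $r$, the claim shows that the limit of $\E A(\gamma_j)$ differs from $h_j$ by an arbitrarily small multiple of $\lambda$. Since $h_0$ and $h_1$ are real, \eqref{rot} forces $|h_1|/\lambda$ to be arbitrarily small.

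However, $\gamma_1$ runs between $S_0$ and $S_2$ in a fixed direction, so its horizontal displacement has a fixed sign up to $O(r)$. If $U$ has a black left-right crossing, then $\gamma_1$ has one end on the right side of $V$. So $|h_1|\ge c\lambda$ by Lemma \ref{rsw}(b), a contradiction.
\end{proof}

\begin{Lemma}\label{contact}
If $D\psi^x(z_0)=0$, then $M(x)=0$.
\end{Lemma}

\begin{proof}
Condition on there being a white circuit of cells that surround $V$ and lie within distance $r/10$ of it. The probability of this event is at least some $\kappa>0$ depending on $r/\lambda$. Let $U$ be the connected domain containing $V$ that is enclosed by the outermost such circuit. Given $U$, its cells are unconditioned, and all cells adjacent to it are white.

Apply Lemma \ref{orth}(a) to the wired division of $U$ with weights $\partial x$. By colour symmetry we may take the outer cell to be white. Average over $U$. The right-hand side of the identity is at least $m(x)\lambda^2-o(1)$.

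The loops of the wired division are loops of $\delta\Gamma$. By (R1), the rims that do not pass through the outer cell are rims of $\delta\Gamma$. We split the left-hand side into four classes.
\begin{enumerate}
\item[(i)] Rims not through the outer cell, on loops with at most $k$ edges that border only cells inside $V$. The conditioning does not affect these loops. They contribute at most $m_k(x)\lambda^2+o(1)$.
\item[(ii)] Rims not through the outer cell, on the other loops with at most $k$ edges. These lie within distance $r$ of $\partial V$, and contribute at most $Cr\lambda$, by Lemma \ref{orth}(a).
\item[(iii)] Rims not through the outer cell, on longer loops. They contribute at most $C\kappa^{-1}(m_\infty(x)-m_k(x))+o(1)$, by Lemma \ref{averages}(c).
\item[(iv)] Rims through the outer cell. By (R3) and colour symmetry, they contribute at most $2\,\E\sum_\alpha|A(\alpha)|^2+Cr\lambda$, where the sum is over the arcs of $U$. The last term accounts for the ends of the arcs.
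\end{enumerate}
Letting $k\to\infty$, we get
\[
M(x)\lambda^2\le Cr\lambda+4\lim\E\sum_\alpha|J(\alpha)|^2+4\lim\E\sum_\alpha|\Delta\psi(\alpha)|^2 .
\]
By Proposition \ref{arcs}, the first two terms tend to zero with $r$.

For the third, fix $s>0$. Let $\chi$ be a cut-off function which equals one near $\partial U$, vanishes at distance more than $s\lambda$ from $\partial V$, and has Lipschitz constant $O(1/(s\lambda))$. Replacing $\psi$ by $\chi\cdot(\psi-\psi(z_0))$ does not change $\Delta\psi(\alpha)$. Since $D\psi(z_0)=0$, the new function has Lipschitz constant at most $C$ when $\lambda$ is small enough. So \eqref{bessel} bounds the third term by $Cs\lambda^2$. Thus $0\le M(x)\le Cs$ for every $s>0$.
\end{proof}

\section{Proofs of the remaining results}\label{rest}

\subsection{Cardy's formula}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $x\ne0$ satisfy $M(x)=0$. The form $M$ is deterministic, so we use the same $x$ for all realisations.

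Let $D$ be a polygon whose boundary is divided into three arcs $S_0,S_1,S_2$. Let $U$ consist of the cells that meet $\overline D$ and those that they enclose. Its boundary is a closed curve converging uniformly to $\partial D$. Split the outer cell into $O_0,O_1,O_2$ along the three arcs, and define $\rho_j$ as in Lemma \ref{orth}(b). This rim passes through a black path of cells from $O_{j+1}$ to $O_{j+2}$. Let $H_j(z)$ be the probability that this path separates $z$ from $O_j$.

By Lemma \ref{rsw}(c), the functions $H_j$ are asymptotically equicontinuous on $\overline D$. Pass to a subsequence along which they converge uniformly, keep the same names for the limits, and put $F=\sum_j\tau^jH_j$.

The boundary values are the usual ones \cite{Smirnov,KS}. On $S_j$ we have $H_j=0$, by Lemma \ref{rsw}(c). For $z\in S_j$, the other two functions are the probabilities of black crossings of the quad defined by $z$, in its two directions. By duality and colour symmetry they add up to one. Hence $F$ maps $\partial D$ monotonically, with degree $\pm1$, onto the boundary of the triangle with corners $1,\tau,\tau^2$.

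Fix a real $\eta\in C_c^\infty(D)$, and apply Lemma \ref{orth}(a) with weights $\eta\,\partial x$. By Lemma \ref{averages}(b), the loops with at most $k$ edges use up all of the right-hand side except $(m(x)-m_k(x))\int\eta^2+o(1)$. Since $M(x)=0$, letting $k\to\infty$ gives $\E|Z(\rho_j;\eta\,\partial x)|^2\to0$. So by Lemma \ref{orth}(b),
\begin{equation}\label{Szero}
\Phi(x)\to0,\qquad\text{where }\ \Phi(y):=\tau^j\,\E Z(\rho_j;\eta\,\partial y)\ \text{ for }y\in\cX .
\end{equation}

We now compute the limit of $\Phi(y)$ for real $y$. Since $\re\E Z(\rho_j;\eta\,\partial y)=\re(\tau^{-j}\Phi(y))$, we have
\[
\Phi(y)=\tfrac23\sum_j\tau^j\,\E\re Z(\rho_j;\eta\,\partial y).
\]
Complete the black path of $\rho_j$, outside $U$, to a simple cycle of cells of $\delta\Gamma$. Join the points $z_c$ along it to form a closed polygon. By \eqref{deriv}, $\re Z(\rho_j;\eta\,\partial y)$ equals the integral of $\eta\,dy$ along this polygon, up to $C\sum_{t\in\rho_j}d(t)^2$. The expectation of this error tends to zero, by Lemmas \ref{averages}(a) and \ref{rsw}(c).

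For a junction $t$, let $T_t$ be the oriented triangle spanned by the points $z_c$ of its three cells. The polygon is the boundary of the sum of the $T_t$ over the enclosed junctions. Its winding number is therefore bounded by $\sum_t\one_{T_t}$. Outside a neighbourhood of the cycle of the size of the mesh, the winding number is, up to sign, the indicator of the enclosed region. The same two lemmas show that this neighbourhood makes a vanishing contribution in expectation. By Stokes' theorem,
\[
\Phi(y)\to\pm\tfrac23\int_DF\,d\eta\wedge dy .
\]
Both sides are complex-linear in $y$. So \eqref{Szero} gives $dF\wedge dx=0$ in $D$, in the sense of distributions.

Suppose that $x$ were not invertible, and take $D$ convex. Then $F$ would be constant on the level segments of $x$. Its boundary map would factor through an interval and have degree zero, which is false. So $x$ is invertible, and $F\circ x^{-1}$ is holomorphic on $x(D)$. By the argument principle it is the conformal map onto the triangle. This identifies the limit. Reading off $F$ at a fourth boundary point shows that the crossing probability of $U$ converges to $\Cardy(x(Q))$, for every polygonal quad $Q$.

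For a general quad, choose two polygonal quads, one slightly longer and narrower and the other slightly shorter and wider. For small $\delta$, a crossing of the first gives a crossing of $Q$, which gives a crossing of the second. Their Cardy values can be made arbitrarily close, by the continuity of conformal maps under uniform convergence of Jordan boundaries \cite{Pom}. This proves the first assertion.

Finally, suppose that the law is invariant, modulo scaling, under a rotation $\sigma$ of order at least three. Then $\Cardy(x\sigma(Q))=\Cardy(x(Q))$ for all $Q$. The linear map $x\sigma x^{-1}$ thus preserves the moduli of all quads, so it is a similarity. This forces $x$ to be a similarity, possibly reversing orientation.
\hfill$\Box$

\subsection{Ergodic divisions}\label{ends}

\noindent{\bf Proof of Proposition \ref{erg}.}
(a) Let $\mathbb Q$ be the Palm measure. That is, $\langle f\rangle$ is the expected sum of $f$ over the cells with $z_c$ in a fundamental domain, divided by the area of this domain. In the continuous case use the unit square. The multiparameter ergodic theorem gives \eqref{av} for rectangles with a corner at the origin. Inclusion and exclusion gives it for all rectangles.

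(b) Put $\langle f\rangle=E[f(\Gamma,c_0)/|c_0|]$. We use the following results from \cite{GMS}, Section 2. Take an independent uniform dyadic system, with squares $S_k$ containing the origin and increasing to the plane. For every non-negative scale invariant function $G$, the average of $G(\Gamma-z)$ over $z\in S_k$ converges almost surely to $E\,G(\Gamma)$. The same holds on all dyadic subsquares of $S_k$ of any fixed depth. Under the moment condition, the diameters of the cells meeting $S_k$ are negligible compared with the side of $S_k$.

Apply this with $G=f(\Gamma,c_0)/|c_0|$. The integral of $G(\Gamma-z)$ over a set $Y$ is $\sum_cf(\Gamma,c)|c\cap Y|/|c|$. Suppose that \eqref{av} fails for some $R$ along a sequence $\delta_i\to0$ determined by $\Gamma$. By independence, with probability at least $1/2$ there are infinitely many $i$ for which some $S_k$ of side at most $C_R/\delta_i$ contains a neighbourhood of $\delta_i^{-1}R$ of comparable size. Approximating $\delta_i^{-1}R$ from inside and outside by subsquares of fixed depth gives a contradiction.
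\hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{dac}.}
Delete from the hexagonal lattice all edges between hexagons of the same cluster. What remains is a division, ergodic under the lattice translations. The cell of a cluster $C$ has degree at most $6|C|$. By translation invariance, $\langle e\rangle$ is thus at most a constant times $E[(1+\diam C_0)^2]$. Theorem \ref{main} applies.

For $q\ge1$, the random cluster measure is ergodic and invariant under the lattice symmetries \cite{Grimmett}. For $p<p_c(q)$, the diameter of $C_0$ has an exponential tail \cite{DRT}.
\hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{lqg}.}
For $\gamma\le\sqrt2$ we have $16/\gamma^2\ge8$. The cells are then closed Jordan domains, and their boundaries form a plane graph dual to a triangulation \cite{DMS,Tutte}. So they define a division. Two cells share at most two boundary arcs, so $\deg(c)$ is at most twice the number of neighbours of $c$.

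By \cite{Tutte}, Proposition 3.1, this cell configuration is translation invariant and ergodic modulo scaling, and $\diam(c_0)^2/|c_0|$ times the number of neighbours of $c_0$ has finite mean. Its law is invariant under rotations. The result follows from Proposition \ref{erg}(b) and Theorem \ref{main}.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BCM} A. B\'alint, F. Camia, R. Meester, Sharp phase transition and critical behaviour in 2D divide and colour models, \emph{Stochastic Process. Appl.} {\bf 119}, 937--965 (2009); arXiv:0708.3349.

\bibitem{Beffara} V. Beffara, Is critical 2D percolation universal?, \emph{In and Out of Equilibrium 2}, Progr. Probab. {\bf 60}, Birkh\"auser, 31--58 (2008).

\bibitem{CN} F. Camia, C.M. Newman, Two-dimensional critical percolation: the full scaling limit, \emph{Comm. Math. Phys.} {\bf 268}, 1--38 (2006).

\bibitem{Cardy} J.L. Cardy, Critical percolation in finite geometries, \emph{J. Phys. A} {\bf 25}, L201--L206 (1992).

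\bibitem{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for random-cluster and Potts models via decision trees, \emph{Ann. of Math.} {\bf 189}, 75--99 (2019).

\bibitem{DMS} B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees, \emph{Ast\'erisque} {\bf 427} (2021).

\bibitem{Feng} Y. Feng, A heuristic derivation of Cardy's formula for the high-temperature Ising model, arXiv:2611.35535 (2026).

\bibitem{Grimmett} G. Grimmett, \emph{The Random-Cluster Model}, Springer (2006).

\bibitem{GMS} E. Gwynne, J. Miller, S. Sheffield, An invariance principle for ergodic scale-free random environments, \emph{Acta Math.} {\bf 228}, 303--384 (2022).

\bibitem{Tutte} E. Gwynne, J. Miller, S. Sheffield, The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity, \emph{Ann. Probab.} {\bf 49}, 1677--1717 (2021).

\bibitem{DaC} O. H\"aggstr\"om, Coloring percolation clusters at random, \emph{Stochastic Process. Appl.} {\bf 96}, 213--242 (2001).

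\bibitem{HS} N. Holden, X. Sun, Convergence of uniform triangulations under the Cardy embedding, \emph{Acta Math.} {\bf 230}, 93--203 (2023).

\bibitem{KS} M. Khristoforov, S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612 (2021).

\bibitem{OAI} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint, github.com/openai/math (23 September 2026).

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer (1992).

\bibitem{Smirnov} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris} {\bf 333}, 239--244 (2001).

\end{thebibliography}
\end{document}
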